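\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\oo}{\infty}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\oA}{\overline A}
\newcommand{\oH}{\overline H}
\newcommand{\ou}{\overline u}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Pathwise viscosity solutions as diffusive scaling limits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the diffusive scaling limit of quasilinear parabolic equations whose coefficients are periodic in space and random in time. Either some plane moves ballistically, or the solutions converge in law to the pathwise viscosity solution of a second-order equation of Lions and Souganidis, driven by a Brownian motion with values in a space of Hamiltonians. There is no convexity assumption and no separation between the time scales of the noise and of the medium, and the result comes with an error estimate. The same class of limits is obtained for monotone recursions with common noise. For a first-order Hamilton--Jacobi equation with two noises, we show that the limit becomes strictly parabolic exactly at the diffusive scaling.
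\end{abstract}

\section{Introduction}

Given a Lipschitz function $u_0:\RR^d\to\RR$, a horizon $T>0$, and a small parameter $\eps>0$, let $u^\eps$ solve
\begin{equation}\label{E:eq}
u^\eps_t=a\Big(Du^\eps,\frac x\eps,\frac t{\eps^2}\Big):D^2u^\eps+\frac1\eps H\Big(Du^\eps,\frac x\eps,\frac t{\eps^2}\Big)\quad\text{in }\RR^d\times(0,T],\qquad u^\eps(\cdot,0)=u_0.
\end{equation}
The uniformly elliptic matrix $a(p,y,\tau)$ and the Hamiltonian $H(p,y,\tau)$ are periodic in $y$, and random and stationary in $\tau$. We have $u^\eps(x,t)=\eps U(x/\eps,t/\eps^2)$, where $U$ solves an equation with no small parameter. A model is
\begin{equation}\label{E:model}
U_\tau=\Delta U+\sum_{i=1}^m\xi^i(\tau)H^i(DU,y),
\end{equation}
which describes an interface in a periodic medium pushed by fluctuating fields $\xi^i$.

Since the fields act on all of space at once, their randomness should survive as $\eps\to0$. The natural candidates for the limit are the equations
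\begin{equation}\label{E:limit}
d\ou=\oA(D\ou):D^2\ou\;dt+\cB(D\ou,\circ\,dt)\quad\text{in }\RR^d\times(0,T],\qquad\ou(\cdot,0)=u_0.
\end{equation}
Here $\cB$ is a \emph{Brownian Hamiltonian}, that is, a continuous centered Gaussian field with $\EE[\cB(p,t)\cB(p',s)]=\min(s,t)Q(p,p')$ for some kernel $Q$. If $\cB(p,t)=\sum_i\oH{}^i(p)B^i(t)$ with Brownian motions $B^i$, the last term of \eqref{E:limit} is $\sum_i\oH{}^i(D\ou)\circ dB^i$. Such equations are solved in the pathwise viscosity sense of Lions and Souganidis \cite{LS1,LS2,LS3}, and Seeger \cite{SePerron} constructed the solutions intrinsically by Perron's method. We denote the solution by $S[\cB]$; see Definition \ref{D:solution}.

Macroscopic limits are one of the motivations for this theory \cite{So}, but the known derivations are restrictive. Seeger \cite{SeHom,SeMix} homogenized first-order equations with one signal and a convex Hamiltonian. With several signals, his results require the noise to be mild, that is, so slow that the medium relaxes between its oscillations. Mildness is also required for the monotone schemes of \cite{SeSchemes} and for the sharp interface limits described in \cite{So}. Equation \eqref{E:eq} has no such separation of scales. At the diffusive scaling, stochastic limits are known for linear equations \cite{CKP,KP}, and deterministic limits for certain nonlinear ones \cite{BCN,CDS}. The related question of long-time behavior is studied in \cite{GGLS}.

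Our main result identifies the limit of \eqref{E:eq} under a necessary and sufficient condition. Convergence in law of solutions always refers to the locally uniform topology.

\begin{theorem}\label{T:main}
Assume \eqref{A:smooth}, \eqref{A:structure}, and \eqref{A:mixing}. There exist smooth deterministic functions $\oH:\RR^d\to\RR$ and $\oA:\RR^d\to S^d$, with $\oA$ positive definite, and random fields $\cB^\eps$ converging in law to a Brownian Hamiltonian $\cB$ that is smooth in $p$, with the following properties.
\begin{enumerate}
\item[(a)] If $u_0(x)=p\cdot x$, then $u^\eps(x,t)=p\cdot x+\eps^{-1}\oH(p)t+\cB^\eps(p,t)+O(\eps)$. In particular, $u^\eps$ diverges if $\oH(p)\ne0$.
\item[(b)] If $\oH\equiv0$, then, for every Lipschitz $u_0$, $u^\eps$ converges in law to the solution of \eqref{E:limit}. Moreover, for all $R,N>0$ and $\theta\in(0,1/3)$ there is a constant $C$ such that, with probability at least $1-C\eps^N$,
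\begin{equation}\label{E:rate}
\sup_{\RR^d\times[0,T]}\big|u^\eps-S[\cB^\eps]\big|\le C\eps^\theta\quad\text{for every $R$-Lipschitz $u_0$.}
\end{equation}
\item[(c)] If $\big(a(p,-y,\tau),-H(p,-y,\tau)\big)$ has the same law as $(a,H)$, then $\oH\equiv0$.
\end{enumerate}
\end{theorem}

For \eqref{E:model}, part (c) applies when the $H^i$ are even in $y$ and $\xi$ has the same law as $-\xi$. An example is $U_\tau=\Delta U+\xi^1|DU|^2+\xi^2f(y)$ with $f$ even. To our knowledge, this is the first derivation of a second-order equation with nonlinear gradient noise from a spatially oscillating problem at the diffusive scaling.

The same limits arise from order-preserving recursions. Let $Z\subset\RR^d$ be finite, let $\Psi_n:\RR^Z\to\RR$ be random maps that are nondecreasing and commute with constants, and define
\begin{equation}\label{E:scheme}
u^\eps(x,(n+1)\eps^2)=\eps\Psi_n\Big(\big(\eps^{-1}u^\eps(x+\eps\zeta,n\eps^2)\big)_{\zeta\in Z}\Big),\qquad u^\eps(\cdot,0)=u_0,
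\end{equation}
with linear interpolation in time. The gradient of $\Psi_n$ at $(p\cdot\zeta)_{\zeta\in Z}$ is a probability vector $\pi_n(p,\cdot)$ on $Z$. Set
\begin{equation}\label{E:schemecoefs}
h_n(p):=\Psi_n\big((p\cdot\zeta)_{\zeta\in Z}\big),\qquad
A_n(p):=\frac12\sum_{\zeta\in Z}\pi_n(p,\zeta)\,(\zeta-Dh_n(p))^{\otimes2}.
\end{equation}

\begin{theorem}\label{T:scheme}
Assume \eqref{A:scheme} and $\EE h_0\equiv0$. For every Lipschitz $u_0$, the solution of \eqref{E:scheme} converges in law to that of \eqref{E:limit}, with $\oA=\EE A_0$ and $Q(p,p')=\sum_{n\in\ZZ}\EE[h_0(p)h_n(p')]$. If $\oA$ is positive definite, then \eqref{E:rate} holds, with $\cB^\eps$ the rescaled and interpolated partial sums of the $h_n$.
\end{theorem}

This is a counterpart, for smooth rules with common noise, of the results of Barles and Souganidis \cite{BS} and of Chatterjee and Souganidis \cite{CS}. It also identifies the limit of the Lax--Friedrichs scheme of \cite{SeSchemes}, for smooth Hamiltonians, when it is driven by a random walk that has not been regularized.

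The last result shows that the diffusive scaling differs in kind from the mild ones, even when there is no diffusion to begin with. We consider an instance of the two-signal model of \cite{SeMix},
\begin{equation}\label{E:firstorder}
u^\eps_t=\frac1{\eps^\gamma}\,\xi^1\Big(\frac t{\eps^{2\gamma}}\Big)|u^\eps_x|+\frac1{\eps^\gamma}\,\xi^2\Big(\frac t{\eps^{2\gamma}}\Big)\cos\frac{2\pi x}\eps\quad\text{in }\RR\times(0,T],\qquad u^\eps(\cdot,0)=u_0,
\end{equation}
where $\xi^1$ and $\xi^2$ are constant on the intervals $[2n,2n+2)$, and their values are independent fair signs. The limit found in \cite{SeMix}, for small $\gamma$, is a first-order equation. Put $\varphi(y):=y-\frac1{2\pi}\sin2\pi y$ and, for $|p|\le3/4$,
\begin{equation}\label{E:explicit}
\begin{aligned}
y_*(p)&:=\varphi^{-1}\Big(\frac{1-|p|}2\Big)\in\Big(\frac14,\frac12\Big],&\qquad\vartheta(p)&:=\frac1{1-\cos2\pi y_*(p)}\in\Big[\frac12,1\Big),\\
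g_1(p)&:=\frac{|p|-1}2+\frac1\pi,&g_2(p)&:=\frac{1-|p|}2-2y_*(p).
\end{aligned}
\end{equation}

\begin{theorem}\label{T:firstorder}
Let $u_0$ have Lipschitz constant at most $3/4$, and let $u^\eps$ be the viscosity solution of \eqref{E:firstorder}. If $0<\gamma<1$, then $u^\eps$ converges in law to $u_0+\sqrt2B^1$. If $\gamma=1$, then $u^\eps$ converges in law to the solution, with initial datum $u_0$, of the strictly parabolic equation
\[
d\ou=\frac{\vartheta(\ou_x)(1-\vartheta(\ou_x))}{16}\,\ou_{xx}\,dt+\frac{4+g_1(\ou_x)}{2\sqrt2}\circ dB^1+\frac{g_1(\ou_x)}4\circ dB^2+\frac{g_2(\ou_x)}4\circ dB^3,
\]
where $B^1,B^2,B^3$ are independent Brownian motions.
\end{theorem}

The viscosity appears because a corner formed while $\xi^1$ has one sign is opened when the sign changes, and the new value depends on both sides of the corner. This resembles the way in which curvature arises in the games of Kohn and Serfaty \cite{KS}.

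All three theorems are proved by building barriers. These combine the solution of the doubled equation used by Lions and Souganidis \cite{LS2,So} with correctors, in the spirit of Evans \cite{E} and of Capuzzo-Dolcetta and Ishii \cite{CDI}. The correctors solve time-dependent cell problems, in which the usual ergodic constant is replaced by a stationary process $h(p,\tau)$. We never average $h$. Its whole rough part is carried by the function that penalizes the doubled variables, and this is why no mildness is needed. We do not treat general first-order equations, or noise that is already white at the microscopic level, and we do not claim that the exponent $1/3$ is optimal.

\subsection*{Organization of the paper}
Section \ref{S:assumptions} lists the hypotheses. The limit equation and its coefficients are defined in Section \ref{S:prelim}. Theorems \ref{T:main} and \ref{T:scheme} are proved in Section \ref{S:barriers}, and Theorem \ref{T:firstorder} in Section \ref{S:firstorder}. The Appendix contains a gradient bound.

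\subsection*{Notation}
We write $S^d$ for the symmetric $d\times d$ matrices, $X:Y=\operatorname{tr}(XY)$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. A number $R>0$ is fixed, $u_0$ is $R$-Lipschitz, and $P:=\{p\in\RR^d:|p|\le R+1\}$. The norm of $C^k(P)$ is the sum of the suprema of the derivatives of orders $0,\dots,k$. Constants $c,C>0$ are deterministic. They may depend on $R$, $T$, and the data, but not on $\eps$ or $u_0$. The parameter $\eps$ is always assumed to be small.

\section{Assumptions}\label{S:assumptions}

The coefficients of \eqref{E:eq}, which we call the environment, are defined for all $\tau\in\RR$, and
\begin{equation}\label{A:smooth}
\left\{\begin{aligned}
&\text{$a$ and $H$ are $\ZZ^d$-periodic in $y$ and smooth in $(p,y)$; they and all their}\\
&\text{derivatives in $(p,y)$ are piecewise continuous in $\tau$, and are bounded by}\\
&\text{deterministic constants when $p$ is bounded.}
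\end{aligned}\right.
\end{equation}
Piecewise continuous means that there are locally finitely many jumps. At a jump, coefficients and time derivatives are understood as left limits. We also assume that, for some $\lambda,C_0>0$,
\begin{equation}\label{A:structure}
a\ge2\lambda I,\qquad|D_ya|\le C_0,\qquad|D_yH|\le C_0(1+|p|).
\end{equation}
The growth of $H$ in $p$ is otherwise unrestricted. As for the randomness,
\begin{equation}\label{A:mixing}
\left\{\begin{aligned}
&\text{the law of the environment is invariant under $\tau\mapsto\tau+1$, and its}\\
&\text{restrictions to $(-\oo,s]$ and $[s+C_0,\oo)$ are independent for every $s$.}
\end{aligned}\right.
\end{equation}
Set $F(X,p,y,\tau):=a(p,y,\tau):X+H(p,y,\tau)$, so that the unscaled equation is
\begin{equation}\label{E:micro}
U_\tau=F(D^2U,DU,y,\tau).
\end{equation}
The following deterministic result is proved in the Appendix.

\begin{lemma}\label{L:lipschitz}
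Assume \eqref{A:smooth} and \eqref{A:structure}. For each $R$-Lipschitz $U_0$, \eqref{E:micro} has a unique solution with $U(\cdot,0)=U_0$ such that $DU$ and $U-U_0$ are bounded on bounded time intervals. It is smooth in $y$ for $\tau>0$, and $|DU|\le C$ for all $\tau\ge0$. If $U_0$ is linear, then $|D^kU|\le C_k$ for all $k\ge1$ and $\tau\ge0$.
\end{lemma}

For the recursion \eqref{E:scheme}, the environment on $[n,n+1)$ is $\Psi_n$, and we assume that
\begin{equation}\label{A:scheme}
\left\{\begin{aligned}
&\text{$(\Psi_n)_{n\in\ZZ}$ satisfies \eqref{A:mixing}; $\Psi_n$ is nondecreasing in each variable;}\\
&\text{$\Psi_n(\cdot+k)=\Psi_n+k$ for $k\in\RR$; and $\Psi_n$ is smooth, with derivatives of}\\
&\text{every order $\ge0$ bounded on bounded sets by deterministic constants.}
\end{aligned}\right.
\end{equation}

\section{Preliminary results and the definition of the limit}\label{S:prelim}

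\subsection{The doubled equation and the solution map}

Let $\cH$ be the space of functions $f(p)+k|p|$ with $f\in C^2(P)$ and $k\in\RR$, normed by $\|f\|_{C^2(P)}+|k|$. The term $k|p|$ is needed only for Theorem \ref{T:firstorder}. We write $\|\cdot\|$ for the supremum of this norm over $t\in[0,T]$.

For $\delta>0$ and $\cD\in C([0,T];\cH)$ with $\|\cD\|\le\delta$, define
\begin{equation}\label{E:Gamma}
\Gamma^*(p,t):=\delta\big(|p|^2+2|p|\big)-\cD(p,t),\qquad\Gamma(z,t):=\max_{p\in P}\big(p\cdot z-\Gamma^*(p,t)\big).
\end{equation}
The function $\Gamma^*-\delta|p|^2/2$ is convex in $p$. Hence the maximizer is unique, equals $D\Gamma(z,t)$, and is $\delta^{-1}$-Lipschitz in $z$. Also
\begin{equation}\label{E:cone}
\big|\Gamma(z,t)-(R+1)|z|\big|\le C\delta.
\end{equation}
If $\cD$ is piecewise $C^1$ in time with values in $\cH$, then $D\Gamma$ is Lipschitz in $t$, and the envelope theorem gives
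\begin{equation}\label{E:Gammaeq}
\Gamma_t=\cD_t(D\Gamma,t).
\end{equation}

Let $\oA\ge0$ be continuous. For $\nu\ge0$ and $\cC\in C^1([0,T];\cH)$, denote by $S_\nu[\cC]$ the viscosity solution of
\begin{equation}\label{E:smoothpath}
v_t=(\oA(Dv)+\nu I):D^2v+\cC_t(Dv,t),\qquad v(\cdot,0)=u_0,
\end{equation}
with $v-u_0$ bounded \cite{CIL,GGIS}. By comparison with its translates, $v$ is $R$-Lipschitz in $x$, so the values of the coefficients outside $P$ are irrelevant. The next lemma is a version of the stability estimate of Lions and Souganidis.

\begin{lemma}\label{L:stability}
If $\|\cC-\cC'\|\le\delta$, then $|S_\nu[\cC]-S_0[\cC']|\le C(\delta+\nu/\delta)$ on $\RR^d\times[0,T]$.
\end{lemma}

\begin{proof}
Let $v=S_\nu[\cC]$ and $v'=S_0[\cC']$, and define $\Gamma$ with $\cD=\cC-\cC'$. For $\mu,\eta>0$, the function
\[
v(x,t)-v'(x',t)-\Gamma(x-x',t)-\mu t-\eta\langle x\rangle
\]
attains its maximum, by \eqref{E:cone}. Suppose that this happens at a time $t_0>0$, with $x-x'=z_0$, and put $p=D\Gamma(z_0,t_0)$. For large $K$, the function
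\[
\Gamma(z_0,t)+p\cdot(z-z_0)+\delta^{-1}|z-z_0|^2+K|t-t_0|^2
\]
touches $\Gamma$ from above at $(z_0,t_0)$, and may replace it. The theorem of sums \cite[Theorem 8.3]{CIL} gives matrices $X\le X'$ of norm at most $C/\delta$ such that, as $\eta\to0$,
\[
\mu+\Gamma_t(z_0,t_0)\le(\oA(p)+\nu I):X-\oA(p):X'+\cC_t(p,t_0)-\cC'_t(p,t_0)+o(1).
\]
By \eqref{E:Gammaeq}, $\mu\le C\nu/\delta+o(1)$. Thus, for $\mu>C\nu/\delta$ and small $\eta$, the maximum is attained at $t=0$, where it is at most $C\delta$. Taking $x=x'$ bounds $v-v'$. The bound for $v'-v$ is obtained by exchanging the two functions.
\end{proof}

\begin{definition}\label{D:solution}
The map $S_\nu$ extends uniquely to a Lipschitz map on $C([0,T];\cH)$. We write $S=S_0$, and call $S[\cB]$ the pathwise viscosity solution of \eqref{E:limit}.
\end{definition}

The extension exists by Lemma \ref{L:stability}, which also gives
\begin{equation}\label{E:viscosity}
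|S_\nu[\cB]-S[\cB]|\le C\sqrt\nu.
\end{equation}
For finitely many signals and bounded data, $S[\cB]$ is the solution of \cite{LS1,LS2,LS3}, since that solution is the limit of the same approximations.

\subsection{Fluctuations of time averages}

A random function $g(p,\tau)$, smooth in $p$ and piecewise continuous in $\tau$, is called \emph{quasilocal} if $g=\sum_{j\ge0}g^{(j)}$, where the terms have three properties. Each $g^{(j)}$ is a function of the environment that commutes with unit time shifts. The function $g^{(j)}(\cdot,\tau)$ depends only on the environment in $[\tau-j-1,\tau+1]$. For every $R$ and $k$, $\|g^{(j)}(\cdot,\tau)\|_{C^k(P)}\le Ce^{-cj}$. The \emph{mean} and the \emph{fluctuation} of $g$ are
\[
\overline g(p):=\EE\int_0^1g(p,\tau)\,d\tau,\qquad\cG^\eps(p,t):=\eps\int_0^{t/\eps^2}\big(g(p,\tau)-\overline g(p)\big)\,d\tau.
\]

\begin{lemma}\label{L:clt}
Let $g$ be quasilocal, $k\ge0$, and $\beta<1/2$. Every moment of the $\beta$-H\"older norm of $\cG^\eps:[-1,T+1]\to C^k(P)$ is bounded uniformly in $\eps$. For scalar $g$, $\cG^\eps$ converges in law in $C([0,T];C^k(P))$ to the Brownian Hamiltonian with
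\[
Q(p,p')=\sum_{n\in\ZZ}\operatorname{Cov}\Big(\int_0^1g(p,\tau)\,d\tau,\int_n^{n+1}g(p',\tau)\,d\tau\Big).
\]
\end{lemma}

\begin{proof}
Fix $p$ and a derivative of $g^{(j)}$ in $p$, and center its integrals over $n$ consecutive unit intervals. By \eqref{A:mixing}, these variables split into at most $C(j+1)$ families of independent variables, each bounded by $Ce^{-cj}$. By Hoeffding's inequality, their sum has $L^q$ norm at most $C_q(j+1)e^{-cj}\sqrt n$. Summing over $j$ and using the Sobolev embedding in $p$, we find
\[
\EE\|\cG^\eps(\cdot,t)-\cG^\eps(\cdot,s)\|^q_{C^k(P)}\le C|t-s|^{q/2}\quad\text{for all }q\ge2.
\]
For $|t-s|\le\eps^2$ this follows directly from the boundedness of $g$. Kolmogorov's criterion gives the first claim and, since $k$ is arbitrary, tightness.

The same bound shows that the terms with $j>J$ contribute little to $\cG^\eps$, uniformly in $\eps$, when $J$ is large. The sum of the other terms has a finite range of dependence, so the central limit theorem of Hoeffding and Robbins \cite{HR} identifies the finite-dimensional limits.
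\end{proof}

\subsection{The cell problems}

We look for functions $\chi(p,y,\tau)\in\RR$ and $\psi(p,y,\tau)\in S^d$, periodic with zero average in $y$, and for $h(p,\tau)\in\RR$ and $A(p,\tau)\in S^d$, such that, for all $\tau\in\RR$,
\begin{align}
\chi_\tau+h&=F(D_y^2\chi,p+D_y\chi,y,\tau),\label{E:cell1}\\
\psi_\tau+A&=\cL\psi+G.\label{E:cell2}
\end{align}
Here $\cL=\hat a:D_y^2+b\cdot D_y$ is the linearization of \eqref{E:cell1}, so that $\hat a=D_XF$ and $b=D_pF$ at the arguments in \eqref{E:cell1}. The symmetric matrix $G$ is defined by
\begin{equation}\label{E:G}
Ge\cdot e=\hat ae\cdot e+2\hat ae\cdot D_y(e\cdot\chi_p)+(e\cdot\chi_p)\,(b-h_p)\cdot e\qquad(e\in\RR^d),
\end{equation}
where $\chi_p$ and $h_p$ are gradients in $p$. We solve these problems by starting in the remote past, as Sinai \cite{Si} did for the forced Burgers equation.

\begin{lemma}\label{L:cell}
There are solutions of \eqref{E:cell1} and \eqref{E:cell2} that are bounded by deterministic constants for $p\in P$, together with all their derivatives in $(p,y)$. The functions $h$ and $A$ are quasilocal, and the mean of $A$ is positive definite.
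\end{lemma}

\begin{proof}
We first record a linear fact. Consider a uniformly elliptic operator without zeroth-order term, whose coefficients are periodic and have bounded derivatives of all orders in $y$. By Aronson's estimates \cite{A}, its heat kernel on the torus is at least $c$ whenever the elapsed time is between $1$ and $2$. So its evolution contracts the oscillation by a fixed factor in each unit of time. By parabolic regularity, for every $k$,
\begin{equation}\label{E:gap}
\text{the evolution from $s$ to $\tau$ has norm at most $C_ke^{-c(\tau-s)}$ on $C^k(\RR^d/\ZZ^d)/\RR$.}
\end{equation}

Let $U^s$ solve \eqref{E:micro} for $\tau>s$, with $U^s(y,s)=p\cdot y$. By uniqueness,
\[
U^s=p\cdot y+\chi^s(p,y,\tau)+\int_s^\tau h^s(p,\tau')\,d\tau',
\]
where $\chi^s$ is periodic with zero average. The pair $(\chi^s,h^s)$ solves \eqref{E:cell1}, and $h^s$ is the average in $y$ of the right-hand side. Lemma \ref{L:lipschitz} bounds all the $y$-derivatives of $\chi^s$. Modulo functions of time, each $p$-derivative of $\chi^s$ solves the linearized equation, with zero initial datum and a source involving only lower $p$-derivatives. By \eqref{E:gap}, Duhamel's formula, and induction, all derivatives of $\chi^s$ and $h^s$ in $(p,y)$ are bounded uniformly in $s$ and $\tau$. The same argument bounds the solution $(\psi^s,A^s)$ of \eqref{E:cell2} with coefficients built from $(\chi^s,h^s)$ and with $\psi^s=0$ at time $s$.

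For $s'<s$, the periodic function $U^s-U^{s'}$ solves a homogeneous linear equation to which \eqref{E:gap} applies. Hence $\chi^s-\chi^{s'}$ and $h^s-h^{s'}$ are $O(e^{-c(\tau-s)})$. By interpolation, so are their derivatives in $(p,y)$. Then $\psi^s-\psi^{s'}$ solves a linear equation with an exponentially small source, and the same estimates follow for it and for $A^s-A^{s'}$. The limits as $s\to-\oo$ solve the cell problems. Quasilocality follows from
\[
h=h^{\lfloor\tau\rfloor}+\sum_{j\ge1}\big(h^{\lfloor\tau\rfloor-j}-h^{\lfloor\tau\rfloor-j+1}\big)
\]
and the corresponding formula for $A$.

Finally, let $|e|=1$ and $\eta=e\cdot\chi_p$. Differentiating \eqref{E:cell1} gives $\eta_\tau=\cL\eta+(b-h_p)\cdot e$. By \eqref{E:cell2} and \eqref{E:G}, the function $J:=\psi e\cdot e-\eta^2/2+\int_0^\tau Ae\cdot e$ therefore solves
\[
J_\tau-\cL J=\hat a(e+D_y\eta)\cdot(e+D_y\eta).
\]
The right-hand side is nonnegative, and its average in $y$ is at least $2\lambda$. By the lower bound on the heat kernel, $\min_yJ$ increases by at least $c$ in every two units of time. Since $\psi$ and $\eta$ are bounded, $\int_0^nAe\cdot e\ge cn-C$. Taking expectations and letting $n\to\oo$ proves the last claim.
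\end{proof}

The objects in Theorem \ref{T:main} can now be defined. The functions $\oH$ and $\oA$ are the means of $h$ and $A$, $\cB^\eps$ is the fluctuation of $h$, and $\cB$ is its limit from Lemma \ref{L:clt}. We write $\cN^\eps$ for the fluctuation of $A$. For the recursion, the same notation is used with $h(\cdot,\tau):=h_n$ and $A(\cdot,\tau):=A_n$ for $\tau\in[n,n+1)$.

\section{The barrier construction}\label{S:barriers}

In the lemmas of this section, $\oH\equiv0$ and $r:=\eps^{1/3}$, so that $\eps r^{-2}=r$. The proof has two steps. The first is to approximate $S[\cB^\eps]$ by a function that is smooth on the scale $r$.

\begin{definition}\label{D:profile}
A pair $(\cC,w)$, with $\cC\in C^1([0,T];\cH)$ and $w:\RR^d\times[0,T]\to\RR$ smooth in $x$ and piecewise $C^1$ in $t$, is a $(\delta,M)$-profile if
\begin{gather}
\|\cB^\eps-\cC\|\le\delta,\qquad|w-S[\cB^\eps]|\le\delta,\qquad|Dw|\le R+\tfrac12,\label{E:close}\\
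\big|w_t-A(Dw,t/\eps^2):D^2w-\cC_t(Dw,t)\big|\le\delta,\label{E:residual}\\
r\|\cC_t\|+\sum_{j=2}^4r^{j-1}|D^jw|+\sum_{j=0}^2r^{j+1}|D^jw_t|\le M.\label{E:scales}
\end{gather}
\end{definition}

\begin{lemma}\label{L:profile}
Suppose that $\oA$ is positive definite, and let $\theta\in(0,1/3)$ and $N>0$. With probability at least $1-C\eps^N$, a $(C\eps^\theta,C)$-profile exists for every $R$-Lipschitz $u_0$.
\end{lemma}

The second step is deterministic. It shows that the existence of a profile forces $u^\eps$ to be close to $S[\cB^\eps]$.

\begin{lemma}\label{L:barrier}
If there is a $(\delta,M)$-profile, then the solution of \eqref{E:eq} satisfies $|u^\eps-S[\cB^\eps]|\le C\delta+C_Mr$.
\end{lemma}

\begin{lemma}\label{L:discrete}
Let $\nu\in[0,1]$, and suppose that there is a $(\delta,M)$-profile with $A+\nu I$ and $S_\nu$ in place of $A$ and $S$. Then the solution of \eqref{E:scheme} satisfies $|u^\eps-S_\nu[\cB^\eps]|\le C(\delta+\nu/\delta)+C_Mr$, with $C$ independent of $\nu$.
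\end{lemma}

We deduce the theorems first, and then prove the three lemmas.

\begin{proof}[Proof of Theorem \ref{T:main}]
If $u_0(x)=p\cdot x$, then, in the notation of the proof of Lemma \ref{L:cell}, $u^\eps=p\cdot x+\eps\chi^0+\eps\int_0^{t/\eps^2}h^0$. Since $|h^0-h|\le Ce^{-c\tau}$, this gives (a).

Lemmas \ref{L:profile} and \ref{L:barrier} give \eqref{E:rate}. By Lemma \ref{L:clt} and the continuity of $S$, $S[\cB^\eps]$ converges in law to $S[\cB]$. This proves (b).

If $U$ solves \eqref{E:micro}, then $-U(-y,\tau)$ solves the equation with the reflected coefficients in (c). This transformation fixes the plane $p\cdot y$, and so changes $h$ into $-h$. If it preserves the law of the environment, then $\oH=-\oH$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:scheme}]
If $\oA$ is positive definite, argue as above, using Lemma \ref{L:discrete} with $\nu=0$. In general, fix $\nu\in(0,1]$ and apply Lemma \ref{L:profile} to $A+\nu I$. With probability tending to one, there is a $(\sqrt\nu,M)$-profile, where $M$ depends on $\nu$. Lemma \ref{L:discrete} and \eqref{E:viscosity} give $|u^\eps-S[\cB^\eps]|\le C\sqrt\nu+C_Mr$. Since $\nu$ is arbitrary, $u^\eps-S[\cB^\eps]\to0$ uniformly, in probability.
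\end{proof}

\begin{proof}[Proof of Lemma \ref{L:profile}]
Set $\delta:=\eps^\theta\ge r$ and $\kappa:=r\delta$. Consider the event that the increments of $\cB^\eps$ and $\cN^\eps$ over all subintervals of $[-1,T+1]$ of length at most $\kappa$ have $C^{10}(P)$ norm at most $\delta$. Since $\theta<1/3$, $\kappa^\beta/\delta$ is a positive power of $\eps$ for some $\beta<1/2$. By Lemma \ref{L:clt}, the event has probability at least $1-C\eps^N$. We work on it.

Let $\rho_\kappa$ be a standard mollifier in time, supported in $[-\kappa,\kappa]$, and put
\[
\cC:=\cB^\eps*\rho_\kappa,\qquad\Theta:=\eps\big(\cN^\eps-\cN^\eps*\rho_\kappa\big).
\]
In the norm of $C^{10}(P)$, we have $|\cB^\eps-\cC|\le\delta$ and $|\del_t^j\cC|\le C_j\delta\kappa^{-j}\le C_jr^{1-2j}$ for $j\ge1$, as well as
\begin{equation}\label{E:Theta}
|\Theta|\le r^3\delta,\qquad\Theta_t=A(\cdot,t/\eps^2)-\oA+O(r^2).
\end{equation}

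Let $v$ solve \eqref{E:smoothpath} with $\nu=0$ and with $u_0$ mollified on the scale $r$. Then $|Dv|\le R$, and $|v-S[\cB^\eps]|\le C\delta$ by comparison and Lemma \ref{L:stability}. The function $r^{-1}v(rx,r^2t)$ solves a uniformly parabolic quasilinear equation with first-order term $r\cC_t(p,r^2t)$. The derivatives of this term and of the initial datum are bounded independently of $r$. The H\"older estimate for the gradient and the Schauder estimates \cite[Chapters XII and IV]{Lie} yield
\[
|D^jv|\le Cr^{1-j}\quad(1\le j\le6),\qquad|D^jv_t|\le Cr^{-1-j}\quad(0\le j\le4).
\]
Define $w:=v+\Theta(Dv,t):D^2v$. By \eqref{E:Theta}, $|D^j(w-v)|\le C\delta r^{2-j}$ for $0\le j\le4$. Since $\Theta_t$ is bounded in $C^{10}(P)$, \eqref{E:close} and \eqref{E:scales} follow, with $C\delta$ and $C$ in place of $\delta$ and $M$. Moreover,
\[
w_t=v_t+\Theta_t(Dv,t):D^2v+O(\delta)=A(Dv,t/\eps^2):D^2v+\cC_t(Dv,t)+O(\delta).
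\]
Replacing $v$ by $w$ on the right costs at most $Cr^{-1}|D(w-v)|+C|D^2(w-v)|\le C\delta$. This gives \eqref{E:residual}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:barrier}]
It is enough to bound $u^\eps-w$ from above, because $-u^\eps$ solves a problem of the same type. Define $\Gamma$ by \eqref{E:Gamma} with $\cD=\cB^\eps-\cC$. In what follows, $y=x/\eps$ and $\tau=t/\eps^2$, the function $w$ and its derivatives are evaluated at $(x-z,t)$, and $p=Dw$ and $X=D^2w$. Constants in $O(\cdot)$ may depend on $M$. Set
\[
V(x,z,t):=w+\eps\chi(p,y,\tau)+\eps^2\psi(p,y,\tau):X.
\]
Note that $z$ translates $w$ but not the medium. By \eqref{E:scales} and Lemma \ref{L:cell},
\begin{equation}\label{E:expansion}
\begin{aligned}
V_t&=w_t+\eps^{-1}\chi_\tau+\psi_\tau:X+O(r),&\qquad-D_zV&=p+\eps X\chi_p+O(\eps r),\\
D_xV&=p+D_y\chi+\eps q+O(\eps r),&\eps D_x^2V&=D_y^2\chi+\eps Y+O(\eps r),
\end{aligned}
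\end{equation}
where
\begin{align*}
q&=X\chi_p+D_y(\psi:X),\\
Y_{ij}&=X_{ij}+\sum_k\big(X_{ik}\chi_{p_ky_j}+X_{jk}\chi_{p_ky_i}\big)+\psi_{y_iy_j}:X.
\end{align*}
Both $q$ and $Y$ are $O(r^{-1})$, and \eqref{E:G} gives $\hat a:Y+b\cdot q=(\cL\psi+G):X+h_p\cdot X\chi_p$. Expanding $F$ and using the two cell problems, we obtain
\begin{equation}\label{E:Fexpansion}
\eps^{-1}F(\eps D_x^2V,D_xV,y,\tau)=\eps^{-1}(\chi_\tau+h)+(\psi_\tau+A):X+h_p\cdot X\chi_p+O(r).
\end{equation}

For $\mu,\eta>0$, consider
\[
u^\eps(x,t)-V(x,z,t)-\Gamma(z,t)-\mu t-\eta\langle x\rangle.
\]
This function attains its maximum, by \eqref{E:cone}, because $u^\eps-w(x,t)$ is bounded and $|Dw|\le R+1/2$. Suppose that it does so at a positive time. There $D\Gamma=-D_zV$. By \eqref{E:Gammaeq}, \eqref{E:scales}, and \eqref{E:expansion},
\begin{equation}\label{E:Gammaexpansion}
\Gamma_t=\eps^{-1}h(D\Gamma,\tau)-\cC_t(D\Gamma,t)=\eps^{-1}h(p,\tau)+h_p\cdot X\chi_p-\cC_t(p,t)+O(r).
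\end{equation}
The equation for $u^\eps$ and ellipticity give
\[
\mu+V_t+\Gamma_t\le\eps^{-1}F(\eps D_x^2V,D_xV,y,\tau)+C_{\eps,M}\,\eta.
\]
Insert \eqref{E:expansion}, \eqref{E:Fexpansion}, and \eqref{E:Gammaexpansion}. All the terms containing $h$, $\chi$, or $\psi$ cancel, and \eqref{E:residual} leaves
\[
\mu\le A(p,\tau):X+\cC_t(p,t)-w_t+C_Mr+C_{\eps,M}\,\eta\le\delta+C_Mr+C_{\eps,M}\,\eta.
\]
Hence, if $\mu>\delta+C_Mr$ and $\eta$ is small, the maximum is attained at $t=0$. There it is at most $C\delta+C_M\eps$, by \eqref{E:cone} and \eqref{E:close}. Take $z=0$ and let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:discrete}]
Again we prove only the upper bound. Let $t_n=n\eps^2$, let $\Gamma$ be as in the previous proof, and let $m_n$ be the least number such that
\begin{equation}\label{E:induction}
u^\eps(x,t_n)\le w(x-z,t_n)+\Gamma(z,t_n)+m_n\quad\text{for all }x,z\in\RR^d.
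\end{equation}
Then $m_0\le C\delta$, and it suffices to show that $m_{n+1}\le m_n+\eps^2(\delta+d\nu/\delta+C_Mr)$.

Fix $x$, and let $z'$ minimize $w(x-z',t_{n+1})+\Gamma(z',t_{n+1})$. Put $x'=x-z'$, $p=Dw(x',t_{n+1})$, and $X=D^2w(x',t_{n+1})$. Then $X\ge-\delta^{-1}I$, and $p=D\Gamma(z',t_{n+1})$ lies in the interior of $P$. Hence $z'$ is a subgradient of $\Gamma^*(\cdot,t_{n+1})$ at $p$. Now
\[
\Gamma^*(\cdot,t_n)=\Gamma^*(\cdot,t_{n+1})+\eps h_n-c_n,\qquad c_n:=\cC(\cdot,t_{n+1})-\cC(\cdot,t_n),
\]
and $c_n$ has Lipschitz constant $O(\eps^2/r)$. So $\Gamma^*(\cdot,t_n)$ has a subgradient $z$ at $p$ with $z-z'=\eps Dh_n(p)+O(\eps^2/r)$, and
\[
\Gamma(z,t_n)=p\cdot z-\Gamma^*(p,t_n)=\Gamma(z',t_{n+1})+p\cdot(z-z')-\eps h_n(p)+c_n(p).
\]
Use \eqref{E:induction} with this $z$ at the points $x+\eps\zeta$, and expand $w$ about $x'$ using \eqref{E:scales}. With
\[
K:=w(x',t_n)+\Gamma(z',t_{n+1})-\eps h_n(p)+c_n(p)+m_n,
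\]
the result is
\[
u^\eps(x+\eps\zeta,t_n)\le K+\eps p\cdot\zeta+\frac{\eps^2}2X:(\zeta-Dh_n(p))^{\otimes2}+O(\eps^2r).
\]
Since $\Psi_n$ is nondecreasing and commutes with constants, its first-order Taylor expansion at $(p\cdot\zeta)_{\zeta\in Z}$ and \eqref{E:schemecoefs} give
\[
u^\eps(x,t_{n+1})\le K+\eps h_n(p)+\eps^2A_n(p):X+O(\eps^2r).
\]
On the other hand, integrating \eqref{E:residual} over $[t_n,t_{n+1}]$ yields
\[
w(x',t_{n+1})\ge w(x',t_n)+\eps^2(A_n(p)+\nu I):X+c_n(p)-\eps^2(\delta+C_Mr).
\]
Since $\nu\operatorname{tr}X\ge-d\nu/\delta$, these two inequalities imply
\[
u^\eps(x,t_{n+1})\le w(x',t_{n+1})+\Gamma(z',t_{n+1})+m_n+\eps^2(\delta+d\nu/\delta+C_Mr).
\]
By the choice of $z'$, this is the required bound on $m_{n+1}$.
\end{proof}

\section{The first-order equation}\label{S:firstorder}

To prove Theorem \ref{T:firstorder}, we reduce \eqref{E:firstorder} exactly to a recursion. The function $U(y,\tau):=\eps^{-1}u^\eps(\eps y,\eps^{1+\gamma}\tau)$ solves
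\[
U_\tau=\sigma_n\big(|U_y|+\varsigma_n\cos2\pi y\big)\quad\text{for }nL<\tau<(n+1)L,\qquad L:=2\eps^{\gamma-1}\ge2.
\]
Here $\sigma_n$ and $\varsigma_n$ are the successive values of $\xi^1$ and $\xi^1\xi^2$, and they are independent fair signs. Let $\Lambda_n$ be the set where $\varsigma_n\cos2\pi y=1$, which is $\ZZ$ or $\ZZ+\frac12$. By comparison, $|U(y+1,\tau)-U(y,\tau)|\le3/4$ at all times. Recall that $\varphi$ is odd, $\varphi'(y)=1-\cos2\pi y$, and $\varphi(y+1)=\varphi(y)+1$.

\begin{lemma}\label{L:pinning}
Let $Y_0=\sigma_nU(\cdot,nL)$ and $Y_1=\sigma_nU(\cdot,(n+1)L)$. For $k\in\Lambda_n$ and $y\in\RR$,
\[
Y_1(k)=L+\max_{y'\in\RR}\big(Y_0(y')-|\varphi(y'-k)|\big),\qquad Y_1(y)=\max_{k\in\Lambda_n}\big(Y_1(k)-|\varphi(y-k)|\big).
\]
The maxima are attained with $|y'-k|\le1$ and $|y-k|\le1$ respectively.
\end{lemma}

\begin{proof}
We may assume that $\Lambda_n=\ZZ$. By the control formula, $Y_1(y)-L$ is the maximum of $Y_0(\omega(L))-\int_0^L\varphi'(\omega)$ over curves $\omega$ with $\omega(0)=y$ and $|\dot\omega|\le1$. Let $y'=\omega(L)$. We claim that, for some $k\in\ZZ$,
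\begin{equation}\label{E:cost}
\int_0^L\varphi'(\omega)\ge|\varphi(y-k)|+|\varphi(y'-k)|.
\end{equation}
This is clear if $\omega$ visits $k$. Otherwise, let $s\in(0,1/2]$ be its least distance to $\ZZ$. After a translation and a reflection, $\omega$ stays in $[s,1-s]$ and visits $s$. Since $\varphi'\ge\varphi'(s)$ on this interval,
\[
\int_0^L\varphi'(\omega)\ge\varphi(y)+\varphi(y')-2\varphi(s)+\varphi'(s)\big(L-2(1-2s)\big).
\]
As $\varphi(s)\le s\varphi'(s)$ and $L\ge2$, \eqref{E:cost} follows.

Set $M_k:=\max_{y'}(Y_0(y')-|\varphi(y'-k)|)$. By \eqref{E:cost}, $Y_1(y)\le L+\max_k(M_k-|\varphi(y-k)|)$. The unit increments of $Y_0$, and hence those of $M$, are at most $3/4$ in absolute value, while those of $\varphi$ equal $1$. So the maxima are attained with $|y'-k|\le1$ and $|y-k|\le1$. The curve that runs at unit speed from $y$ to $k$, waits, and then runs to $y'$ is therefore admissible, and it gives equality. In particular, $Y_1(k)=L+M_k$.
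\end{proof}

\begin{lemma}\label{L:recursion}
Let $n\ge1$, $W=U(\cdot,nL)$, $k\in\Lambda_n$, and $W_\pm=W(k\pm\frac12)$. If $\varsigma_n=\varsigma_{n-1}$, then $U(k,(n+1)L)=\sigma_nL+W(k)$. Otherwise,
\begin{equation}\label{E:recursion}
U(k,(n+1)L)=\sigma_nL+\frac{W_++W_-}2+\sigma_{n-1}\,g_i(W_+-W_-),
\end{equation}
where $i=1$ if $\sigma_n=\sigma_{n-1}$, and $i=2$ if $\sigma_n\ne\sigma_{n-1}$.
\end{lemma}

\begin{proof}
The map $U\mapsto-U(-y,\tau)$ reverses every $\sigma_n$ and preserves every $\varsigma_n$. Using it and a translation, we may assume that $\sigma_{n-1}=1$ and $\Lambda_{n-1}=\ZZ$. Then $W(y)=\max_{j\in\ZZ}(W(j)-|\varphi(y-j)|)$. In particular, $|W(y)-W(j)|\le|\varphi(y-j)|$ for $j\in\ZZ$, and the first claim follows from Lemma \ref{L:pinning}.

For the second, take $k=1/2$. By reflection about $1/2$, we may assume that $q:=W(1)-W(0)\ge0$. Put $E(y):=|\varphi(y-\frac12)|$, so that $E'=-(1+\cos2\pi y)$ for $y<1/2$.

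If $\sigma_n=1$, we must compute $\max(W-E)$. For $j\le0$, the function $|\varphi(y-j)|+E(y)$ attains its minimum on $[j,\frac12]$, where its derivative is $-2\cos2\pi y$. The minimum is therefore its value at $1/4$, which is $|j|+\frac12-\frac1\pi$. The terms with $j\ge1$ are symmetric. Hence $\max(W-E)=W(1)-\frac12+\frac1\pi$, which is \eqref{E:recursion} with $i=1$.

If $\sigma_n=-1$, we must compute $\min(W+E)$, which is attained on $[-\frac12,\frac32]$. For $s\in[0,\frac12]$,
\[
(W+E)(-s)\ge W(0)-\varphi(s)+\varphi(\tfrac12+s)=W(0)+\tfrac12+\tfrac1\pi\sin2\pi s\ge(W+E)(0).
\]
The same argument applies to the right of $1$, so we may restrict to $[0,1]$. There $W=\max(W(0)-\varphi,W(1)-1+\varphi)$, and the two branches meet at $y_*=y_*(q)\in(\frac14,\frac12]$. The derivative of $W+E$ is $-2$ on $(0,y_*)$, is $-2\cos2\pi y>0$ on $(y_*,\frac12)$, and is $2$ on $(\frac12,1)$. The minimum is $W(0)+\frac12-2y_*$, which is \eqref{E:recursion} with $i=2$.
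\end{proof}

\begin{proof}[Proof of Theorem \ref{T:firstorder}]
\emph{Step 1: the coefficients.} From \eqref{E:explicit}, $\vartheta$ is smooth and even, $\vartheta(0)=1/2$, and $g_2'(p)=\operatorname{sgn}(p)(\vartheta(p)-\frac12)$. Thus $g_2$ is $C^2$ and $(g_2')^2$ is smooth. Extend $g_2$ to $\RR$ so that it is smooth away from $0$ and $|g_2'|<1/2$, and extend $g_1$ by its formula.

Lemma \ref{L:recursion} then defines nondecreasing maps $\Psi_n$ that commute with constants, with $Z=\{-\frac12,0,\frac12\}$. They form a stationary sequence with finite range of dependence. Let $\tilde u^\eps$ be the corresponding solution of \eqref{E:scheme}. After the first step, the recursion and $U$ differ by $O(1)$ on $\Lambda_0$, by Lemma \ref{L:pinning}. This difference does not increase later, by Lemma \ref{L:recursion}. Each $U(\cdot,nL)$ is $2$-Lipschitz, so $U$ changes by at most $3L$ during a phase. Therefore
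\begin{equation}\label{E:reduction}
u^\eps(x,t)=\tilde u^\eps\big(x,\tfrac12\eps^{2-2\gamma}t\big)+O(\eps^\gamma).
\end{equation}
With $\iota_n:=\varsigma_n\varsigma_{n-1}$,
\[
h_n=L\sigma_n+\frac{1-\iota_n}4\big[(\sigma_{n-1}+\sigma_n)g_1+(\sigma_{n-1}-\sigma_n)g_2\big],\qquad\EE h_n=0.
\]
At the steps with $i=2$, which have probability $1/4$, \eqref{E:schemecoefs} gives $A_n=\frac12(\frac14-(g_2')^2)$. At all other steps we set $A_n=0$. So $\oA>0$, and $\oA=\vartheta(1-\vartheta)/8$ on $[-\frac34,\frac34]$.

Treat $L$ for now as a fixed constant in the rule. The sequences $\sigma_n$, $\iota_n(\sigma_{n-1}+\sigma_n)$, and $\iota_n(\sigma_{n-1}-\sigma_n)$ consist of mutually uncorrelated variables, of variances $1$, $2$, and $2$. By Lemma \ref{L:clt}, applied to their linear combinations, $\cB^\eps$ converges in law in $C([0,T];\cH)$ to
\[
\cB=\Big(L+\frac{g_1}2\Big)B^1+\frac{\sqrt2}4g_1B^2+\frac{\sqrt2}4g_2B^3.
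\]
We claim that $\tilde u^\eps-S[\cB^\eps]\to0$ uniformly, in probability. This does not follow directly from Theorem \ref{T:scheme}, because the rule is not smooth at slope $0$.

\emph{Step 2: profiles.} Fix $\delta>0$. By tightness, there are $\kappa,K>0$ such that, for every $\eps$ and with probability at least $1-\delta$, the function $\cC=\cB^\eps*\rho_\kappa$ satisfies $\|\cB^\eps-\cC\|\le\delta$ and $\|\cC_t\|+\|\cC_{tt}\|\le K$, and $\cN^\eps$ is bounded by $K$ in $C^{10}(P)$.

Let $v$ solve \eqref{E:smoothpath} with $\nu=0$ and with $u_0$ mollified on the scale $\delta$. The equation is uniformly parabolic with Lipschitz coefficients. Hence $v_t$ and $v_{xx}$ are bounded and H\"older continuous, uniformly in $\eps$. Mollifying in $x$ on a small fixed scale gives a function $\tilde v$, within $\delta$ of $v$, that solves the equation up to an error $\delta$. Put $w:=\tilde v+\eps\cN^\eps(\tilde v_x,t)\tilde v_{xx}$. As in the proof of Lemma \ref{L:profile}, $(\cC,w)$ satisfies \eqref{E:close} and \eqref{E:residual} with $C\delta$ in place of $\delta$ when $\eps$ is small. The derivatives in \eqref{E:scales} are bounded uniformly in $\eps$, so $(\cC,w)$ is a $(C\delta,1)$-profile.

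\emph{Step 3: the barrier.} The induction step in the proof of Lemma \ref{L:discrete} uses only two derivatives of $\Psi_n$. It therefore applies to every step except those with $i=1$. Up to an additive constant, which plays no role, such a step takes the maximum or the minimum of $\tilde u^\eps(x\pm\eps/2,t_n)$, and $h_n$ is respectively $|p|/2$ or $-|p|/2$. Define
\[
\hat\Gamma(z):=\max_{p\in P}\big(pz-\Gamma^*(p,t_n)+\eps h_n(p)\big).
\]
For the maximum, $\Gamma(z\pm\eps/2,t_n)\le\hat\Gamma(z)$ for both signs, directly from the definitions. For the minimum, $\hat\Gamma(z)=\min_{|s|\le\eps/2}\Gamma(z+s,t_n)$. Because of the term $|p|$ in \eqref{E:Gamma}, the convex function $\Gamma(\cdot,t_n)$ is minimal on an interval of length at least $2\delta>\eps$. So the minimum over $s$ is attained at one of $s=\pm\eps/2$. In both cases, \eqref{E:induction} gives
\[
\tilde u^\eps(x,t_{n+1})\le w(x-z,t_n)+\hat\Gamma(z)+m_n\quad\text{for all }x,z.
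\]
It remains to account for the increment $c_n$ of $\cC$. This is done by the same induction step, with $\hat\Gamma$ in place of $\Gamma(\cdot,t_n)$ and the identity rule, for which $h$ and $A$ vanish, in place of $\Psi_n$. The lower bound is symmetric. So the conclusion of Lemma \ref{L:discrete} holds, and the claim in Step 1 follows.

\emph{Step 4: conclusion.} If $\gamma=1$, then $L=2$, and \eqref{E:reduction} shows that $u^\eps(x,t)$ converges in law to $S[\cB](x,t/2)$. By Brownian scaling, this is the solution of the stated equation.

If $\gamma<1$, write $\tilde u^\eps$ as the solution of the recursion with $L=0$ plus the partial sums of $\eps L\sigma_n$. In \eqref{E:reduction}, the first term is evaluated at times tending to zero, so it converges to $u_0$ by the claim in Step 1. The second is a sum of about $t\eps^{-2\gamma}/2$ independent signs multiplied by $2\eps^\gamma$, and converges in law to $\sqrt2B^1(t)$.
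\end{proof}

\appendix
\section{The gradient bound}

The argument is the two-point method of Ishii and Lions \cite{IL}, with the splitting of the diffusion matrix used by Priola and Wang \cite{PW}.

\begin{proof}[Proof of Lemma \ref{L:lipschitz}]
Uniqueness and comparison for Lipschitz solutions are classical \cite{CIL,GGIS}. Truncate the coefficients for large $|p|$, mollify them in time, and approximate $U_0$ locally uniformly by smooth $R$-Lipschitz functions with large integer periods. This can be done so that \eqref{A:structure} is preserved, and the approximate problems have smooth periodic solutions. We bound their gradients independently of the approximation.

By comparison, $|U(y+k,\tau)-U(y,\tau)|\le R|k|$ for $k\in\ZZ^d$. Let $\ell=\sqrt d$ and $\phi(s)=K(1-e^{-\beta s})$. The number $\beta$ is fixed below, and then $K$ is chosen so that $\phi'\ge1+R$ on $[0,\ell]$ and $\phi(\ell)-\phi(\ell/2)>2R\ell$. Suppose that
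\[
U(y,\tau)-U(y',\tau)-\phi(|y-y'|)
\]
has a positive maximum over $|y-y'|\le\ell$ and a bounded time interval. At the maximum, $\tau>0$ and $s:=|y-y'|>0$. Also $s<\ell$. Otherwise there is a $k\in\ZZ^d$ with $|y-y'-k|\le\ell/2$ and $|k|\le2\ell$, and replacing $y'$ by $y'+k$ increases the function.

With $e=(y-y')/s$, the gradients of $U$ at $y$ and $y'$ both equal $p=\phi'(s)e$. For all $\zeta,\zeta'\in\RR^d$,
\[
D^2U(y)\zeta\cdot\zeta-D^2U(y')\zeta'\cdot\zeta'\le\Big(\phi''e\otimes e+\frac{\phi'}s(I-e\otimes e)\Big)(\zeta-\zeta')\cdot(\zeta-\zeta').
\]
Taking $\zeta=-\zeta'=e$, and then $\zeta=\zeta'$ orthogonal to $e$, gives $\Delta U(y)-\Delta U(y')\le4\phi''$. Next write $a=\lambda I+\Sigma^2$, where $\Sigma$ is Lipschitz in $y$ by \eqref{A:structure}, and take for $\zeta$ and $\zeta'$ corresponding columns of $\Sigma(p,y,\tau)$ and $\Sigma(p,y',\tau)$. Together with the bound on $D_yH$, this yields
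\[
0\le U_\tau(y,\tau)-U_\tau(y',\tau)\le4\lambda\phi''+C\phi'=(C-4\lambda\beta)\phi',
\]
where $C$ depends only on $d$, $\lambda$, and $C_0$. This is impossible if $\beta>C/(4\lambda)$. Hence $|DU|\le\beta K$ for all time, and the truncation is inactive once its level is large enough.

With the gradient bounded, the H\"older estimate for $DU$ \cite[Chapter XII]{Lie} applies. Spatial Schauder estimates, which need no continuity of the coefficients in time \cite{B}, then bound all derivatives in $y$ away from $\tau=0$, and up to $\tau=0$ for linear data. These estimates are local, and hence uniform in time. Comparison with a mollification of $U_0$ gives $|U-U_0|\le C(1+\tau)$. We may therefore pass to the limit in the approximation.
\end{proof}

\end{document}
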